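\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,esint}
\usepackage[a4paper,centering]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\uno}{\mathbf{1}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\begin{document}
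\title[Scale--invariant random initial conditions]{Scale--invariant random
initial conditions for the fractional Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We solve, globally in time, the two--dimensional Navier--Stokes equations with
dissipation $(-\Delta)^{\gamma/2}$, $\frac32<\gamma<2$, from the Gaussian
initial condition that is invariant under the scaling of the equation. The
amplitude is small but fixed, and the datum lies outside the largest critical
space. All regularizations converge to the same solution, which is a
homogeneous, isotropic, self--similar and non--Gaussian random field.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about random initial conditions that scale exactly as the equation
does, and about how to start a fluid from them without weakening the
nonlinearity. The use of randomness to lower the regularity threshold of a
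Cauchy problem originates with Bourgain \cite{Bou} and with Burq and Tzvetkov
\cite{BT}. Its reach in parabolic problems was examined by Bl\"omker, Cannizzaro
and Romito \cite{BCR}. They subtract the linear evolution of the datum and
estimate a quadratic expression of it by probability. Close to the critical
regularity they add a \emph{local description}, which isolates the part of the
solution responsible for the loss. This takes them to logarithmically
sub--critical data for the Burgers equation, but not out of the critical spaces.

Chevyrev and Mirsajjadi \cite{CM1,CM2} have since covered the whole
sub--critical range for a large class of non--linear heat equations. They point
to the critical Gaussian field as the case in which the structure of the
equation has to come into play. For scalar equations of Allen--Cahn type the
critical case is treated in \cite{GRZ,CD}, with a coupling that is sent to zero,
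and the super--critical one in \cite{PY}. The limits are Gaussian.

Here we consider an incompressible fluid in the plane, with dissipation of order
$\gamma$. The critical regularity is $1-\gamma$. Small deterministic data in the
largest critical space $\dot B^{1-\gamma}_{\infty,\infty}$ are covered by Yu and
Zhai \cite{YZ}. For randomized periodic data, Lin and Wang \cite{LW}, extending
\cite{NPS}, obtain global weak solutions in $H^\sigma$ for $\sigma>1-\gamma$.
The scale--invariant Gaussian field is beyond both results, and to our knowledge
even the existence of a solution starting from it was open. Our findings can be
summarized by the following questions.
\begin{enumerate}
\item\textbf{Can the critical Gaussian field be reached?}
Yes, if $\frac32<\gamma<2$ and the amplitude is below a positive constant.
The solutions with regularized data converge for all positive times, and the
limit does not depend on the regularization (Theorem~\ref{t:main}).
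\item\textbf{Is the initial condition in a critical space?}
No. Its normalized Littlewood--Paley blocks, evaluated at a point, contain a
sequence of independent copies of one Gaussian variable, so they are unbounded.
At every scale there are regions with arbitrarily large Reynolds number, and
there the solution is not a perturbation of the linear one.
\item\textbf{Does the nonlinearity survive?}
Yes, and no renormalization is required. The limit solves the original equation
and is not Gaussian. Its law is a homogeneous self--similar statistical
solution, of the kind proposed by Foias and Temam \cite{FT} for the classical
equations. It also governs the decay of smooth homogeneous Gaussian data
(Corollary~\ref{c:main}).
\item\textbf{What takes the place of the fixed point argument?}
A local description in space. We take from \cite{BCR} the idea of comparing with the
linear evolution. We then set apart what obstructs the comparison. In \cite{BCR} the
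obstruction is a paraproduct. Here it is a random subset of the plane, one for
each scale. On this set we use only the energy, and we show that the set erodes
faster than the datum can rebuild it.
\item\textbf{What is left open?}
We do not treat $\gamma=2$, where the critical field is white noise, nor large
amplitudes. For $1<\gamma\leq\frac32$ we get uniform bounds but not convergence.
Uniqueness means independence of the approximation, and we make no claim on
arbitrary mild solutions.
\end{enumerate}

Several tools are borrowed. Energy estimates with polynomial weights appear in
\cite{FL,BKT}. The vorticity bound adapts the non--linear maximum principle of
Constantin and Vicol \cite{CV}. The comparison of level sets of maximal
functions is in the spirit of Caffarelli and Peral \cite{CP}, and the recursion
with a threshold in Section~\ref{s:stoch} is a spatial relative of the one of
Derrida and Retaux \cite{DR}.

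\section{The main result}

\subsection{Setting of the problem}

Let $\Lambda=(-\Delta)^{1/2}$ on $\R^2$, let $\Pi$ be the Leray projector, and
let $1<\gamma<2$. We study
\begin{equation}\label{e:ns}
\partial_tu+\Lambda^\gamma u+\Pi\Div(u\otimes u)=0,\qquad \Div u=0.
\end{equation}
If $u$ is a solution, so is
\begin{equation}\label{e:scaling}
u_\rho(t,x)=\rho^{\gamma-1}u(\rho^\gamma t,\rho x).
\end{equation}
With $z(t)=\e^{-t\Lambda^\gamma}u_0$, the mild formulation is
\begin{equation}\label{e:mild}
u(t)=z(t)-\int_0^t\e^{-(t-\tau)\Lambda^\gamma}\Pi\Div(u\otimes u)(\tau)\,d\tau.
\end{equation}

\begin{assumption}
The initial condition is
\[
u_0=\lambda\Lambda^{\gamma-2}\Pi T\xi,
\]
where $\lambda>0$, $\xi$ is an $\R^2$--valued white noise on $\R^2$, and $T$ is
a linear contraction of $L^2=L^2(\R^2;\R^2)$.
\end{assumption}

This means $\jb{u_0,f}=\lambda\xi(T^*\Pi\Lambda^{\gamma-2}f)$ for test functions
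$f$, which is well defined because $\gamma>1$. The main case is the identity,
$T=I$, for which the law of $u_0$ is invariant under \eqref{e:scaling}.

We write $T_n\to T$ if $T_n^*f\to T^*f$ for every $f\in L^2$. This topology on
contractions is metrizable. We call $T$ \emph{smoothing} if
$\Lambda^{\gamma-2}\Pi T$ is Hilbert--Schmidt from $L^2$ to $H^m$ for all $m$.
Smoothing contractions are dense: take $T_nf=\psi_{1/n}*(\uno_{B_n}Tf)$, with
$\psi_\delta$ a standard radial mollifier supported in the ball $B_\delta$.

If $T$ is smoothing, then a.\,s.\ $u_0\in H^m$ for all $m$. In that case
\eqref{e:ns} has a unique global solution $u^T$ in $C([0,\infty);H^m)$ for all
$m$, which we call a \emph{smooth solution}. This is classical: the vorticity
$\omega=\curl u$ solves
$\partial_t\omega+u\cdot\nabla\omega+\Lambda^\gamma\omega=0$, so it stays
bounded \cite{CC}, and the Beale--Kato--Majda argument applies \cite{MB}.

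\begin{theorem}\label{t:main}
Let $\frac32<\gamma<2$. There is $\lambda_0>0$ such that, for
$\lambda\leq\lambda_0$, the map $T\mapsto u^T$ extends to all contractions, with
the following properties.
\begin{enumerate}
\item The field $u^T$ is a.\,s.\ continuous on $(0,\infty)\times\R^2$ and
divergence free. If $T_n\to T$, then $u^{T_n}\to u^T$ locally uniformly, in
probability.
\item $\sup_{T,t,x}\E\exp\bigl(t^{1-1/\gamma}|u^T(t,x)|\bigr)<\infty$.
\item Equation \eqref{e:mild} holds a.\,s.\ at every $(t,x)$, the integral being
absolutely convergent in $L^1(\Prob)$. Moreover
$\jb{u^T(t),f}\to\jb{u_0,f}$ in $L^1(\Prob)$ as $t\to0$, for every
$f\in C^\infty_c$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:main}
Under the same hypotheses, the law of $u^I$ is invariant under translations,
rotations and the scaling \eqref{e:scaling}, and it is not Gaussian. There is
$c\in(0,\infty)$ such that
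\[
\E|u^I(t,x)|^2=c\,t^{2/\gamma-2}.
\]
Let $T$ be the Fourier multiplier with an even symbol $\chi:\R^2\to[-1,1]$,
continuous at $0$, with $\chi(0)=1$. Then $(u^T)_\rho\to u^I$ in law as
$\rho\to\infty$, and $t^{2-2/\gamma}\E|u^T(t,x)|^2\to c$ as $t\to\infty$.
\end{corollary}

\subsection{The general strategy}

\subsubsection{Deterministic initial condition}
At time $\ell^\gamma$ the natural length is $\ell$ and the natural velocity is
$\ell^{1-\gamma}$. A contraction argument for \eqref{e:mild} works if, in these
units, $z$ is small at all points and all scales.

\subsubsection{Random initial condition}
For $T=I$ this smallness fails on a positive fraction of the plane at each
scale. We fix a large ratio $L$ between consecutive scales. At each scale we
call a point \emph{bad} if, in some ball around it, the mean energy exceeds a
small threshold $\theta$.

Near the other points $u-z$ is of order $\theta$. Inside the bad set we only
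know that energy is not created and does not travel far. But the energy that
fills $n$ boxes of side $\ell$ up to the threshold fills only $L^{2\gamma-4}n$
boxes of side $L\ell$ up to the next threshold. Since $\gamma<2$, an isolated
bad region shrinks. This is the content of Section~\ref{s:local}.

Bad regions are not isolated, and many small ones could merge into a large one.
In Section~\ref{s:stoch} we rule this out by Gaussian concentration, and we get
exponential moments for their radii, jointly over any set of scales. In
Section~\ref{s:stab} these moments pay for the growth of the difference of two
solutions across the bad set.

\subsection{A short summary of the tools}

Set $\jb x=(1+|x|^2)^{1/2}$, $\varphi(x)=\frac1{2\pi}\jb x^{-3}$ and
$\varphi_R=R^{-2}\varphi(\cdot/R)$. This is the Poisson kernel, and
\begin{equation}\label{e:phi}
|\nabla\varphi|\leq\frac{3\varphi}{\jb x},\qquad
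|\Lambda^\gamma\varphi|\leq C\varphi,\qquad
\varphi_\rho*\varphi_R=\varphi_{\rho+R}\leq3\varphi_R\quad(\rho\leq2R).
\end{equation}
For $f\geq0$, the quantities $\sup_{R\geq\ell}\varphi_R*f(x)$ and
$\sup_{R\geq\ell}\fint_{B_R(x)}f$ are comparable. For $1<r<\infty$, the
Hardy--Littlewood maximal operator is bounded on $L^r(dx)$ and, uniformly in
$R$, on $L^r(\jb{x/R}^{-1}dx)$ \cite{FS}.

If $\Div u=0$, interior estimates for $\Delta u=\nabla^\perp\omega$ give, for
$m<\infty$ and $\delta>0$,
\begin{align}
\|\nabla u\|_{L^m(B_1(x))}
&\leq C_m\bigl(\|\omega\|_{L^\infty(B_2(x))}+\|u\|_{L^2(B_2(x))}\bigr),
\label{e:ell1}\\
|u(x)|&\leq C\bigl(\delta\|\omega\|_{L^\infty(B_\delta(x))}
+\delta^{-1}\|u\|_{L^2(B_\delta(x))}\bigr).\label{e:ell2}
\end{align}

We use Borell's inequality \cite{Bor} in the following form. Let $E$ be a
measurable set of realizations of $\xi$ with $\Prob[E]\geq\frac12$, and let
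$\tau\geq0$. Then, outside an event of probability at most $\e^{-\tau/2}$,
\begin{equation}\label{e:borell}
\xi=\xi'+h\qquad\text{for some }\xi'\in E,\ h\in L^2,\ \|h\|_{L^2}^2\leq\tau.
\end{equation}

Constants $C$ depend only on $\gamma$ and on the exponents fixed in
\eqref{e:exp} below. Constants $C_L$ may also depend on $L$. Neither depends on
$\theta$, $\lambda$ or $T$. Two elementary estimates are postponed to
Lemma~\ref{l:tech}.

\section{Local description}\label{s:local}

This section is deterministic, and $1<\gamma<2$.

\subsection{The weighted energy}

Recall that $2w\cdot\Lambda^\gamma w=\Lambda^\gamma|w|^2+D[w]$, where
\[
D[w](x)=c_\gamma\int\frac{|w(x)-w(y)|^2}{|x-y|^{2+\gamma}}\,dy.
\]

\begin{lemma}\label{l:energy}
Let $u,u'$ be smooth solutions, $w=u-u'$ and $R\geq1$. Set
\[
\mu=\sup_y\frac{|u(y)|+|u'(y)|}{\jb y}
+\bigl\||u|+|u'|\bigr\|_{L^2(\varphi_R)}.
\]
Then
\[
\frac d{dt}\int\varphi_R|w|^2+\int\varphi_RD[w]
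\leq C(1+\mu)\int\varphi_R|w|^2+2\int\varphi_R|\nabla u'||w|^2.
\]
\end{lemma}
\begin{proof}
We have
$\partial_tw+\Lambda^\gamma w+u\cdot\nabla w+w\cdot\nabla u'+\nabla\pi=0$.
Here $\pi=(-\Delta)^{-1}\Div\Div G$ with $G=u\otimes u-u'\otimes u'$, so that
$|G|\leq(|u|+|u'|)|w|$. The left--hand side of the statement equals
\[
\int|w|^2\bigl(u\cdot\nabla\varphi_R-\Lambda^\gamma\varphi_R\bigr)
-2\int\varphi_R(w\cdot\nabla u')\cdot w+2\int\pi\,w\cdot\nabla\varphi_R.
\]
By \eqref{e:phi} the first integral is at most $C(1+\mu)\int\varphi_R|w|^2$.
In the last one we may subtract a constant from $\pi$, since $\Div w=0$.
Write $\tilde f=f(R\,\cdot)$. By \eqref{e:phi} and Lemma~\ref{l:tech}, that
integral is at most
\[
\frac CR\|\tilde w\|_{L^2(\varphi)}
\Bigl(\|\jb y^{-1}\tilde G\|_{L^2(\varphi)}+\int\varphi|\tilde G|\Bigr).
\]
Since $|\tilde G|\leq\mu R\jb y|\tilde w|$ and
$\int\varphi|\tilde G|\leq\mu\|\tilde w\|_{L^2(\varphi)}$, this is bounded by
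$C\mu\int\varphi_R|w|^2$.
\end{proof}

\subsection{Around a point of small energy}

The hypothesis of the next lemma concerns only balls with a given centre. It
allows for large concentrations of energy away from that centre.

\begin{lemma}\label{l:local}
There is $\epsilon_0>0$ with the following property. If $u$ is a smooth solution
and $\sup_{R\geq1}\fint_{B_R}|u(0)|^2\leq\epsilon\leq\epsilon_0$, then for
$0<t\leq2$,
\begin{gather*}
\sup_{R\geq1}\fint_{B_R}|u(t)|^2\leq C\epsilon,\\
|u(t,x)|\leq C\sqrt\epsilon\,t^{-1/\gamma}\jb x,\qquad
|\omega(t,x)|\leq C\sqrt\epsilon\,t^{-2/\gamma}\jb x.
\end{gather*}
\end{lemma}
\begin{proof}
The function $\Theta(t)=\sup_{R\geq1}\int\varphi_R|u(t)|^2$ is continuous.
Suppose that $\Theta\leq\bar\epsilon\leq1$ on $[0,t^*]$, with $t^*\leq2$. On
this interval $\|u\|_{L^2(B_1(x))}\leq C\sqrt{\bar\epsilon}\jb x$. Set
\[
\Omega(t)=\sup_x\frac{|\omega(t,x)|}{\jb x},\qquad
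A=\frac\Omega{\sqrt{\bar\epsilon}}.
\]
By \eqref{e:ell2} with $\delta=1\wedge A^{-1/2}$,
\begin{equation}\label{e:uA}
|u(t,x)|\leq C\sqrt{\bar\epsilon}\,(1+A^{1/2})\jb x.
\end{equation}

Let $x_0$ be a point where the supremum is attained, say with $\omega(x_0)>0$.
Then $g=\Omega\jb\cdot-\omega$ is non--negative and vanishes at $x_0$. Hence
$|\nabla\omega(x_0)|\leq\Omega$. Since $\gamma>1$, the function
$\Lambda^\gamma\jb\cdot$ is bounded, so for $\delta\leq1$,
\[
\Lambda^\gamma\omega(x_0)
\geq-C\Omega+c_\gamma\int\frac{g(y)\,dy}{|x_0-y|^{2+\gamma}}
\geq-C\Omega+c\,\delta^{-\gamma}\psi_\delta*g(x_0).
\]
By convexity $\psi_\delta*\jb\cdot\geq\jb\cdot$. An integration by parts gives
$|\psi_\delta*\omega(x_0)|\leq C_1\delta^{-2}\sqrt{\bar\epsilon}\jb{x_0}$.
If $A\geq2C_1$ we choose $\delta^2=2C_1/A$ and get
$\psi_\delta*g(x_0)\geq\frac12\Omega\jb{x_0}$.

The function $\Omega$ is Lipschitz, and for a.\,e.\ $t$ its derivative is
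$\partial_t\omega(x_0)/\jb{x_0}$. The vorticity equation and \eqref{e:uA} thus
yield, whenever $A\geq2C_1$,
\[
\dot A\leq C(1+A^{1/2})A-cA^{1+\gamma/2}.
\]
As $\gamma>1$, we have $\dot A\leq-\frac c2A^{1+\gamma/2}$ when $A$ exceeds a
constant. Therefore $A\leq Ct^{-2/\gamma}$ on $(0,t^*]$, whatever the value of
$A(0)$. By \eqref{e:uA}, $|u|\leq C\sqrt{\bar\epsilon}\,t^{-1/\gamma}\jb x$.

We now apply Lemma~\ref{l:energy} with $u'=0$. For all $R\geq1$ we have
$\mu\leq Ct^{-1/\gamma}$, which is integrable. So $\Theta\leq C_2\epsilon$ on
$[0,t^*]$, with $C_2$ independent of $\bar\epsilon$ and $t^*$. Take
$\bar\epsilon=2C_2\epsilon$ and $\epsilon_0=1/(2C_2)$. By continuity we can take
$t^*=2$.
\end{proof}

\subsection{The bad set}

Fix $L\geq3$ and $\theta\in(0,1]$. For $j\in\Z$ set
\[
\ell_j=L^j,\qquad t_j=\ell_j^\gamma,\qquad U_j=\ell_j^{1-\gamma},\qquad
I_j=[2t_j,2t_{j+1}],
\]
and $M_jf(x)=\sup_{R\geq\ell_j}\fint_{B_R(x)}|f|$. For a smooth solution $u$
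define
\[
e_j(x)=U_j^{-2}\Bigl(|u(t_j,x)|^2+\frac1{t_j}\int_0^{t_j}|u(t,x)|^2\,dt\Bigr),
\]
and let $n_j$ be the same expression with $z$ in place of $u$. The bad set, and
the depth of a point inside it, are
\[
\Bc_j=\{M_je_j>\theta\},\qquad
d_j(x)=\ell_j^{-1}\dist(x,\R^2\setminus\Bc_j).
\]
The set $\Bc_j$ is open, and it is bounded because $e_j\in L^1$. It is empty for
all sufficiently negative $j$, because $u$ is bounded near $t=0$ and
$U_j\to\infty$ as $j\to-\infty$.

\begin{proposition}\label{p:step}
There are $c_0\in(0,1)$ and $L_0$, depending only on $\gamma$, such that the
following holds for $L\geq L_0$, $\theta\leq\theta_0(L)$ and
$\eta=c_0L^{2-2\gamma}$. For every smooth solution, every $j$ and every
$t\in I_j$,
\begin{equation}\label{e:bounds}
\frac{|u(t)|+(\varphi_{\ell_j}*|u(t)|^2)^{1/2}}{U_j}+t_j|\omega(t)|
\leq C_L\sqrt\theta\,(1+d_j).
\end{equation}
Moreover,
\begin{equation}\label{e:inclusion}
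\Bc_{j+1}\subset\{M_{j+1}n_{j+1}>\theta/4\}\cup\{M_{j+1}\uno_{\Bc_j}>\eta\}.
\end{equation}
\end{proposition}
\begin{proof}
By scaling we may take $j=0$. Let $y\notin\Bc_0$. We apply Lemma~\ref{l:local}
to $L^{\gamma-1}u(1+L^\gamma t,y+Lx)$, with
$\epsilon=L^{2\gamma-2}\theta\leq\epsilon_0$. This gives
\begin{equation}\label{e:confine}
\int_{B_R(y)}|u(t)|^2\leq C\theta R^2\qquad(R\geq L,\ 1\leq t\leq2L^\gamma),
\end{equation}
where $C$ does not depend on $L$. It also gives
$|u(t,x)|+|\omega(t,x)|\leq C_L\sqrt\theta\jb{x-y}$ for $t\in I_0$. Let $y$ be a
point outside $\Bc_0$ closest to $x$. By \eqref{e:confine},
$\int_{B_R(x)}|u(t)|^2\leq C\theta(R+L+d_0(x))^2$ for all $R$. Summing over
dyadic annuli we obtain \eqref{e:bounds}.

By \eqref{e:confine} and the definition of $e_0$ we also have, for
$y\notin\Bc_0$,
\begin{equation}\label{e:history}
\int_0^3\int_{B_R(y)}|u|^2\leq C\theta R^2\qquad(R\geq L).
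\end{equation}

\underline{\textsl{Step 1}}. Let $\mathcal G=\{d_0\leq L\}$. We claim that
\begin{equation}\label{e:heal}
|u(t,x)-z(t,x)|\leq C_L\theta\qquad(x\in\mathcal G,\ 3\leq t\leq L^\gamma).
\end{equation}
By \eqref{e:mild} and Lemma~\ref{l:tech}, the left--hand side is at most
\[
C\int_0^t\rho^{-1}\varphi_\rho*|u(\tau)|^2(x)\,d\tau,\qquad
\rho=(t-\tau)^{1/\gamma}.
\]
Notice that $\rho^{-1}\varphi_\rho(x')\leq C\varphi(x')$ if $\rho\geq1$ or
$|x'|\geq1$. So the times $\tau\leq2$ contribute at most $C_L\theta$, by
\eqref{e:history}. For $\tau\geq2$, by \eqref{e:bounds}, the integrand is at most
\[
\rho^{-1}\sup_{B_1(x)}|u(\tau)|^2+C\varphi*|u(\tau)|^2(x)
\leq C_L\theta(1+\rho^{-1}).
\]
This is integrable in $\tau$, and \eqref{e:heal} follows.

\underline{\textsl{Step 2}}. Suppose that $M_1\uno_{\Bc_0}(x)\leq\eta$. Since
$\eta<1$, there is $y\in B_L(x)\setminus\Bc_0$. Let $R\geq L$, and write
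$e_1=e'+e''$ with
\[
e'=L^{\gamma-2}\int_0^3|u|^2dt,\qquad
e''=L^{2\gamma-2}\Bigl(|u(L^\gamma)|^2+L^{-\gamma}\int_3^{L^\gamma}|u|^2dt\Bigr).
\]
By \eqref{e:history}, $\fint_{B_R(x)}e'\leq CL^{\gamma-2}\theta$. By
\eqref{e:heal}, $e''\leq2n_1+C_L\theta^2$ on $\mathcal G$.

If $x'\in B_R(x)\setminus\mathcal G$, then $L<d_0(x')\leq2R$, and the ball of
radius $d_0(x')$ around $x'$ is contained in $\Bc_0\cap B_{3R}(x)$. By Vitali's
lemma we can choose disjoint balls of this kind, of radii $R_i$, whose
five--fold enlargements cover $B_R(x)\setminus\mathcal G$. Each enlargement is
contained in a ball of radius $6R_i$ centred outside $\Bc_0$. By
\eqref{e:confine},
\[
\int_{B_R(x)\setminus\mathcal G}e''
\leq CL^{2\gamma-2}\theta\sum_iR_i^2
\leq CL^{2\gamma-2}\theta\,|\Bc_0\cap B_{3R}(x)|
\leq Cc_0\theta R^2.
\]
In conclusion
\[
M_1e_1(x)\leq2M_1n_1(x)+\theta\bigl(Cc_0+CL^{\gamma-2}+C_L\theta\bigr).
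\]
We choose $c_0$, then $L_0$, then $\theta_0(L)$, so that the bracket is at most
$\frac12$. This proves \eqref{e:inclusion}.
\end{proof}

\section{Stochastic objects}\label{s:stoch}

Here $1<\gamma<2$ and $T$ is smoothing. Given $s\in(\gamma-1,2\gamma-2)$, we fix
$\alpha$, $q$, $b$ such that
\begin{equation}\label{e:exp}
\gamma-1<\alpha<\frac2q<1\wedge s,\qquad s<b<2\gamma-2.
\end{equation}
We write $f[h]$ for an object $f$ computed with $h$ in place of $\xi$, and
$\|h\|$ for the norm of $h\in L^2$. We also use the scaled norms
$\|f\|_{\ell,r}=(\ell^{-2}\int|f|^r)^{1/r}$.

\subsection{The linear evolution}

The size of the datum at the length scale $\ell$ is measured by
\[
Y_\ell(x)=\ell^{2\gamma-1}|\Lambda^\gamma z(\ell^\gamma,x)|.
\]
The only stochastic object we need is the quadratic expression
\[
N_j=\int_0^\infty\kappa(\ell/\ell_j)\,Y_\ell^2\,\frac{d\ell}\ell,\qquad
\kappa(\sigma)=\sigma^{2-\gamma}\wedge\sigma^{-b}.
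\]

\begin{lemma}\label{l:Y}
We have $n_j\leq C_0N_j$. For $2\leq r<\infty$ and $h\in L^2$,
\begin{gather*}
\|Y_\ell(x)\|_{L^r(\Prob)}\leq C_r\lambda,\\
\sup_\ell\|Y_\ell[h]\|_{\ell,r}^2
+\int_0^\infty\|Y_\ell[h]\|_{\ell,r}^2\frac{d\ell}\ell\leq C_r\lambda^2\|h\|^2.
\end{gather*}
\end{lemma}
\begin{proof}
We have $z(t)=\int_t^\infty\Lambda^\gamma z(\tau)\,d\tau$. By the
Cauchy--Schwarz inequality, with $\epsilon=2\gamma-2-b\in(0,\gamma)$,
\[
|z(\rho^\gamma)|^2\leq C\int_\rho^\infty(\ell/\rho)^\epsilon
\ell^{2-2\gamma}Y_\ell^2\,\frac{d\ell}\ell.
\]
Take $\rho=1$, and also integrate over $\rho\in(0,1)$ against $d(\rho^\gamma)$.
This gives $n_0\leq C_0N_0$, and the other values of $j$ follow by scaling.

By Plancherel's identity,
\[
\|Y_\ell[h]\|_{\ell,2}^2=C\lambda^2\int(\ell|k|)^{4\gamma-4}
\e^{-2(\ell|k|)^\gamma}|\widehat{\Pi Th}(k)|^2\,dk.
\]
This proves the last inequality for $r=2$. For $r>2$, the $L^2$--$L^r$ smoothing
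of the semigroup gives $\|Y_\ell[h]\|_{\ell,r}\leq C\|Y_{\ell'}[h]\|_{\ell',2}$
with $\ell'=2^{-1/\gamma}\ell$. Finally $Y_\ell(x)$ is the norm of a centred
Gaussian vector. As $T$ is a contraction, its variance is at most
$C\lambda^2\ell^2\int(\ell|k|)^{4\gamma-4}\e^{-2(\ell|k|)^\gamma}dk=C\lambda^2$.
\end{proof}

\subsection{A recursion that dominates the bad set}

The inclusion \eqref{e:inclusion} involves sharp thresholds. We replace it with
a recursion that depends on the noise in a Lipschitz way. Set
\[
K=4C_0/\theta,\qquad\Gamma=2\eta^{-1/2},\qquad\nu_j=1\wedge KM_jN_j.
\]
Given $j_0\in\Z$, let $a_{j_0}=0$ and, for $j>j_0$,
\begin{equation}\label{e:rec}
a_j=\Bigl(2\nu_j+\Gamma\bigl(M_ja_{j-1}^2\bigr)^{1/2}-1\Bigr)_+.
\end{equation}
By \eqref{e:inclusion}, Lemma~\ref{l:Y} and induction,
\begin{equation}\label{e:dom}
\Bc_{j_0}=\emptyset\quad\Longrightarrow\quad
a_j\geq1\text{ on }\Bc_j\text{ for all }j\geq j_0.
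\end{equation}

Let $C_*\geq1$ bound the sublinear map $f\mapsto(M_jf^2)^{1/2}$ on $L^q(dx)$ and
on all the spaces $L^q(\jb{x/R}^{-1}dx)$. Such a constant exists since $q>2$.
Recall that $\Gamma=CL^{\gamma-1}$ and $\alpha>\gamma-1$. We now fix $L\geq L_0$,
once and for all, so that
\begin{equation}\label{e:L}
C_*\Gamma L^{-\alpha}\leq\tfrac12.
\end{equation}
All the estimates below are uniform in $j_0$. For $j>j_0$ and $R\geq\ell_j$ set
\[
F_R=F_R(j,x)=K\fint_{B_R(x)}N_j
+\Gamma\Bigl(\fint_{B_R(x)}a_{j-1}^2\Bigr)^{1/2}.
\]

\begin{lemma}\label{l:conc}
For $\tau\geq1$,
\[
\Prob\bigl[F_R>2\|F_R\|_{L^2(\Prob)}+CK\lambda^2(\ell_j/R)^\alpha\tau\bigr]
\leq\e^{-\tau/2}.
\]
\end{lemma}
\begin{proof}
Take $x=0$ to simplify the notation. Write $\delta f=f[\xi+h]-f[\xi]$, and set
\[
\varpi(y)=\jb{y/R}^{-1},\qquad
|f|_q=\Bigl(R^{-2}\int|f|^q\varpi\Bigr)^{1/q}.
\]
By \eqref{e:rec},
$|\delta a_i|\leq2KM_i\delta N_i+\Gamma(M_i|\delta a_{i-1}|^2)^{1/2}$. Therefore
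$|\delta a_i|_q\leq CK|\delta N_i|_q+C_*\Gamma|\delta a_{i-1}|_q$, and
\begin{equation}\label{e:dF}
|\delta F_R|\leq CK\sum_{i\leq j}(C_*\Gamma)^{j-i}|\delta N_i|_q.
\end{equation}

Next, $|\delta(Y_\ell^2)|\leq2Y_\ell Y_\ell[h]+Y_\ell[h]^2$. Define $r$ by
$\frac1r=\frac1q-\frac\alpha2$. By \eqref{e:exp} we have
$\frac1q<\gamma-1<\alpha$, so that $2q<r<\infty$. Hence
\[
X_\ell=\Bigl(R^{-2}\int Y_\ell^r\varpi^{r/q}\Bigr)^{1/r}
\]
satisfies $\|X_\ell\|_{L^2(\Prob)}\leq C\lambda$. H\"older's inequality and
Lemma~\ref{l:Y} give
\[
|Y_\ell Y_\ell[h]|_q\leq C\lambda\|h\|X_\ell(\ell/R)^\alpha,\qquad
|Y_\ell[h]^2|_q\leq C\lambda^2\|h\|^2(\ell/R)^{2/q}.
\]
We integrate against $\kappa(\ell/\ell_i)\,d\ell/\ell$. Since
$\alpha<\frac2q<b$ and $\ell_i\leq R$, we obtain
\[
|\delta N_i|_q\leq(\ell_i/R)^\alpha\bigl(X^{(i)}\|h\|+C\lambda^2\|h\|^2\bigr),
\]
where $X^{(i)}$ does not depend on $h$ and
$\|X^{(i)}\|_{L^2(\Prob)}\leq C\lambda^2$. By \eqref{e:dF} and \eqref{e:L},
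\[
|\delta F_R|\leq K(\ell_j/R)^\alpha\bigl(X\|h\|+C\lambda^2\|h\|^2\bigr),
\qquad\|X\|_{L^2(\Prob)}\leq C\lambda^2.
\]
The event $E=\{F_R\leq2\|F_R\|_{L^2(\Prob)},\ X\leq2\|X\|_{L^2(\Prob)}\}$ has
probability at least $\frac12$, and we conclude by \eqref{e:borell}.
\end{proof}

\begin{lemma}\label{l:sub}
If $K\lambda^2$ is small enough, depending on $L$, then for all $j>j_0$,
$x\in\R^2$ and $R\geq\ell_j$,
\[
\Prob[F_R(j,x)\geq1]\leq\exp\bigl(-\tfrac12(R/\ell_j)^\alpha\bigr).
\]
\end{lemma}
\begin{proof}
Let $\sigma_j=\sup_x\|a_j(x)\|_{L^2(\Prob)}$, so that $\sigma_{j_0}=0$. By
Lemma~\ref{l:Y},
\[
\|F_R(j,x)\|_{L^2(\Prob)}\leq C_1K\lambda^2+\Gamma\sigma_{j-1}.
\]
Suppose that the right--hand side is at most $\frac1{20}$. Passing to dyadic
radii in the maximal functions of \eqref{e:rec}, we find
\[
a_j(x)\leq\Bigl(10\sup_{k\geq0}F_{2^k\ell_j}-1\Bigr)_+
\leq10\sum_{k\geq0}\bigl(F_{2^k\ell_j}-\tfrac1{10}\bigr)_+.
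\]
By Lemma~\ref{l:conc} the $k$--th term has norm at most
$CK\lambda^22^{-k\alpha}$ in $L^2(\Prob)$. Thus $\sigma_j\leq C_2K\lambda^2$.

If $(C_1+\Gamma C_2)K\lambda^2\leq\frac1{20}$, induction shows that
$\|F_R\|_{L^2(\Prob)}\leq\frac1{20}$ for all $j>j_0$. The statement follows from
Lemma~\ref{l:conc} with $\tau=(R/\ell_j)^\alpha$.
\end{proof}

\subsection{The size of the bad set}

The exponent $\alpha$ is less than one, which is too small for
Section~\ref{s:stab}. We use Borell's inequality a second time, both to improve
the exponent and to treat many scales at once.

\begin{proposition}\label{p:tails}
Let $\beta\geq1$ and $\theta\leq\theta_0(L)$. There is $\lambda_0>0$ such that,
for $\lambda\leq\lambda_0$, every smoothing contraction $T$, every finite
$J\subset\Z$ and all points $(x_j)_{j\in J}$,
\[
\E\exp\Bigl(\beta\sum_{j\in J}d_j(x_j)^s\Bigr)\leq2\exp(\beta C_L|J|).
\]
The constant $C_L$ does not depend on $\beta$ or $\theta$.
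\end{proposition}
\begin{proof}
Fix $j_0<\min J$. Let $\hat d_j$ be the supremum of the numbers $R/\ell_j$ such
that $a_j\geq1$ on $B_R(x_j)$, and $0$ if there is none. It is enough to prove
the bound for $\hat d_j$. Indeed \eqref{e:dom} gives $d_j(x_j)\leq\hat d_j$ when
$\Bc_{j_0}=\emptyset$, and we can then let $j_0\to-\infty$ by Fatou's lemma.

\underline{\textsl{Step 1}}. Since $N_j[\xi'+h]\leq N_j[\sqrt2\xi']+2N_j[h]$, we
have $\nu_j[\xi'+h]\leq\nu_j[\sqrt2\xi']+2\nu_j[h]$. By induction,
\begin{equation}\label{e:subadd}
a_j[\xi'+h]\leq a_j[\sqrt2\xi']+g_j,
\end{equation}
where $g_{j_0}=0$ and $g_j=4\nu_j[h]+\Gamma(M_jg_{j-1}^2)^{1/2}$. By \eqref{e:L}
and $\alpha<\frac2q$,
\[
\|g_j\|_{\ell_j,q}\leq4\|\nu_j[h]\|_{\ell_j,q}
+\tfrac12\|g_{j-1}\|_{\ell_{j-1},q}.
\]
Let $p=2/s$, so that $1<p<q$. Since $\nu_j\leq1$, the maximal inequality in
$L^p$ gives
\[
\|\nu_j[h]\|_{\ell_j,q}^{q/p}\leq\|\nu_j[h]\|_{\ell_j,p}
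\leq CK\int_0^\infty\kappa(\ell/\ell_j)(\ell/\ell_j)^{s}
\|Y_\ell[h]\|_{\ell,2p}^2\,\frac{d\ell}\ell.
\]
As $s<b$, the sum over $j$ of $\kappa(\ell/\ell_j)(\ell/\ell_j)^s$ is bounded
uniformly in $\ell$. By Young's inequality for sequences and Lemma~\ref{l:Y},
\begin{equation}\label{e:gsum}
\sum_j\|g_j\|_{\ell_j,q}^{q/p}\leq C\sum_j\|\nu_j[h]\|_{\ell_j,q}^{q/p}
\leq CK\lambda^2\|h\|^2.
\end{equation}

\underline{\textsl{Step 2}}. Call a radius \emph{dyadic} if it has the form
$2^k\ell_{j+1}$ with $k\geq0$. Let $R_j=R_j[\xi']$ be the smallest dyadic radius
such that $F_R(j+1,x_j)[\sqrt2\xi']<1$ for all dyadic $R\geq R_j$.
Lemma~\ref{l:sub}, with $\sqrt2\lambda$ in place of $\lambda$, gives
$\E(R_j/\ell_j)^s\leq C_L$. So the event
\[
E=\Bigl\{\sum_{j\in J}(R_j/\ell_j)^s\leq2C_L|J|\Bigr\}
\]
has probability at least $\frac12$.

Suppose that $a_j[\xi'+h]\geq1$ on $B_R(x_j)$ for a dyadic $R\geq R_j[\xi']$.
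Since $\Gamma\geq2$, the quadratic mean of $a_j[\sqrt2\xi']$ on this ball is at
most $\frac12$. By \eqref{e:subadd} the quadratic mean of $g_j$ is at least
$\frac12$. Hence $(R/\ell_j)^2\leq C\|g_j\|_{\ell_j,q}^q$. It follows that
\[
\hat d_j[\xi'+h]^s\leq C(R_j[\xi']/\ell_j)^s+C\|g_j\|_{\ell_j,q}^{q/p}.
\]
By \eqref{e:gsum} and \eqref{e:borell}, for all $\tau\geq0$,
\[
\Prob\Bigl[\sum_{j\in J}\hat d_j^{\,s}>C_L|J|+CK\lambda^2\tau\Bigr]
\leq\e^{-\tau/2}.
\]
This proves the proposition as soon as $C\beta K\lambda^2\leq\frac14$.
\end{proof}

\section{The stability argument}\label{s:stab}

From now on $\frac32<\gamma<2$, so that we can fix $s\in(1,2\gamma-2)$. Let
$T,T'$ be smoothing contractions. Let $u,u'$ be the corresponding solutions,
with linear evolutions $z,z'$ and depths $d_j,d_j'$. Set $w=u-u'$ and
\[
V_j=1+d_j+d_j',\qquad Z_j=\varphi_{\ell_j}*|(z-z')(2t_j)|^2,\qquad
\Kc_jf=\varphi_{\ell_j}*(V_j^sf).
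\]
The function $V_j$ is bounded, so $\Kc_j$ is a bounded positive operator on
$L^\infty$. Moreover $V_j(y)\leq3V_j(x)\jb{(x-y)/\ell_j}$.

\subsection{One scale}

\begin{lemma}\label{l:one}
There is $\beta_0=\beta_0(L)\geq1$ such that, with $\Ec_j=\exp(\beta_0\Kc_j)$
and $W_j=\Ec_j\bigl(\varphi_{\ell_j}*|w(2t_j)|^2\bigr)$,
\begin{gather}
\varphi_{\ell_j}*|w(t)|^2\leq W_j\qquad(t\in I_j),\label{e:gron}\\
W_j\leq\Ec_j\Bigl(2Z_j+C_L\theta\sum_{i<j}\frac{t_i}{t_j}\,
\varphi_{\ell_j}*(V_i^2W_i)\Bigr).\label{e:duh}
\end{gather}
\end{lemma}
\begin{proof}
To prove \eqref{e:gron} take $j=0$ by scaling, and let
$\Phi=\varphi*|w|^2$. We apply Lemma~\ref{l:energy} with $R=1$ and centre $x$.
By \eqref{e:bounds}, $\mu\leq C_LV_0(x)$. The functions $V_0$ and $\Phi$ vary by
bounded factors on unit balls, so $(1+\mu)\Phi(x)\leq C_L\Kc_0\Phi(x)$.

For the term with $\nabla u'$, let $\vartheta=1-\frac1s\in(0,1)$ and
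$B=B_1(y)$. By H\"older's inequality, \eqref{e:ell1} and \eqref{e:bounds},
\[
\int_B|\nabla u'||w|^2
\leq\|\nabla u'\|_{L^{2/\vartheta}(B)}
\|w\|_{L^2(B)}^{2-2\vartheta}\|w\|_{L^4(B)}^{2\vartheta},\qquad
\|\nabla u'\|_{L^{2/\vartheta}(B)}\leq C_LV_0(y).
\]
The embedding $H^{\gamma/2}(B)\subset L^4(B)$ gives
$\|w\|_{L^4(B)}^2\leq C\int_B(D[w]+|w|^2)$. By Young's inequality, for every
$\epsilon>0$,
\[
\int_B|\nabla u'||w|^2\leq\epsilon\int_BD[w]+C_{L,\epsilon}V_0(y)^s\Phi(y).
\]
We integrate against $\varphi(x-y)\,dy$. For a small $\epsilon$ the first term
is absorbed by the dissipation in Lemma~\ref{l:energy}. Hence
$\partial_t\Phi\leq C_L\Kc_0\Phi$ on $I_0$, and \eqref{e:gron} follows by
iteration.

We turn to \eqref{e:duh}. For $t\in I_i$, by \eqref{e:bounds},
\[
|u\otimes u-u'\otimes u'|\leq C_L\sqrt\theta\,U_iV_i|w|.
\]
If $i<j$, then $\varphi_{\ell_j}$ and $V_i$ vary by bounded factors on balls of
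radius $\ell_i$. Together with \eqref{e:gron}, this gives
\[
\varphi_{\ell_j}*(V_i^2|w(t)|^2)
\leq C\varphi_{\ell_j}*\bigl(V_i^2\,\varphi_{\ell_i}*|w(t)|^2\bigr)
\leq C\varphi_{\ell_j}*(V_i^2W_i).
\]
We subtract the equations \eqref{e:mild} for $u$ and $u'$ at time $2t_j$, and
take the norm in $L^2(\varphi_{\ell_j}(x-\cdot))$. By Lemma~\ref{l:tech} the
kernel is bounded by $C\rho^{-1}\varphi_\rho$, where
$\rho=(2t_j-t)^{1/\gamma}\leq2\ell_j$. By Jensen's inequality and
\eqref{e:phi}, convolution with $\varphi_\rho$ is bounded in this norm. Since
$U_i\int_{I_i}\rho^{-1}dt\leq C_L\ell_i/\ell_j$, we get
\[
\bigl(\varphi_{\ell_j}*|w(2t_j)|^2\bigr)^{1/2}\leq Z_j^{1/2}
+C_L\sqrt\theta\sum_{i<j}\frac{\ell_i}{\ell_j}
\bigl(\varphi_{\ell_j}*(V_i^2W_i)\bigr)^{1/2}.
\]
Now square, use the Cauchy--Schwarz inequality with
$\sum_{i<j}(\ell_i/\ell_j)^{2-\gamma}\leq C$, and apply $\Ec_j$.
\end{proof}

\subsection{All scales}

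\begin{proposition}\label{p:stab}
There are $\theta$ and $\lambda_0$ such that the following holds for
$\lambda\leq\lambda_0$. If $T_n$ and $T_n'$ are smoothing contractions that
converge to the same limit, then for all $j$ and $x$,
\[
\E\sup_{t\in I_j}\varphi_{\ell_j}*|u^{T_n}(t)-u^{T_n'}(t)|^2(x)\to0.
\]
\end{proposition}
\begin{proof}
\underline{\textsl{Step 1}}. Iterating \eqref{e:duh} we obtain
\begin{equation}\label{e:chain}
W_j\leq2\sum_{k\geq0}\ \sum_{j=i_0>\dots>i_k}(C_L\theta)^k\frac{t_{i_k}}{t_j}\,
\Ec_{i_0}\mathcal A_{i_0i_1}\cdots\mathcal A_{i_{k-1}i_k}Z_{i_k},
\end{equation}
where $\mathcal A_{ii'}f=\varphi_{\ell_i}*(V_{i'}^2\Ec_{i'}f)$. To justify this,
fix a realization. Then $V_i\equiv1$ for all but finitely many $i\leq j$, and
$\sup_{i\leq j}\|W_i\|_\infty<\infty$. So the remainder after $k$ iterations is
at most a random constant times $(C_L\theta)^k$. It vanishes in the limit if
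$\theta$ is small.

\underline{\textsl{Step 2}}. For $m\geq1$, $\Kc_i^mf(x)$ is the average of
$V_i(y_1)^s\cdots V_i(y_m)^sf(y_m)$ over a random walk that starts at $x$ and
has steps with density $\varphi_{\ell_i}$. Moreover
\[
\frac{\beta_0^m}{m!}\prod_{l=1}^mV_i(y_l)^s
\leq\frac1m\sum_{l=1}^m\frac{(\beta_0V_i(y_l)^s)^m}{m!}
\leq\frac{2^{-m}}m\sum_{l=1}^m\e^{2\beta_0V_i(y_l)^s}.
\]
Thus there is a deterministic probability kernel $Q_i$, independent of $T$ and
$T'$, such that for $f\geq0$,
\[
\Ec_if(x)\leq2\int\e^{2\beta_0V_i(y)^s}f(y')\,Q_i(x;dy,dy').
\]
We also have $V_i^2\leq C\e^{V_i^s}$. So the expression
$\Ec_{i_0}\mathcal A_{i_0i_1}\cdots\mathcal A_{i_{k-1}i_k}Z_{i_k}(x)$ is at most
$C^{k+1}$ times a deterministic average, over the points $x_l,y_l,y'$, of
\[
\exp\Bigl(\sum_{l=0}^kV_{i_l}(x_l)^s\Bigr)
\exp\Bigl(2\beta_0\sum_{l=0}^kV_{i_l}(y_l)^s\Bigr)Z_{i_k}(y').
\]
The levels $i_l$ are distinct, and $V_i^s\leq C(1+d_i^s+d_i'^{\,s})$. We use
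H\"older's inequality and Proposition~\ref{p:tails}, with a value of $\beta$
that depends only on $L$. The product of the two exponentials then has norm at
most $C_L^{k+1}$ in $L^2(\Prob)$. Therefore
\begin{equation}\label{e:series}
\E W_j(x)\leq C_L\sum_{k\geq0}\ \sum_{j=i_0>\dots>i_k}(C_L\theta)^k
\frac{t_{i_k}}{t_j}\int\|Z_{i_k}(y')\|_{L^2(\Prob)}\,Q(dy'),
\end{equation}
where the probability measure $Q$ depends on the chain and on $x$, but not on
$T,T'$.

\underline{\textsl{Step 3}}. Each component of $(z-z')(t,y)$ has the form
$\lambda\xi((T-T')^*f_{t,y})$. Here $f_{t,y}\in L^2$ is a row of the kernel of
$\e^{-t\Lambda^\gamma}\Lambda^{\gamma-2}\Pi$, and
$\|f_{t,y}\|\leq Ct^{1/\gamma-1}$. Hence
$\|Z_i(y')\|_{L^2(\Prob)}\leq C\lambda^2U_i^2$. Along $T_n,T_n'$ this norm tends
to zero for all $i$ and $y'$.

The sum of $(C_L\theta)^k$ over the chains that end at $i=j-m$ is at most
$(1+C_L\theta)^m$. Also $U_i^2t_i/t_j=U_j^2L^{-(2-\gamma)m}$. We fix
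$\theta\leq\theta_0(L)$ so small that Step~1 applies and
$1+C_L\theta<L^{2-\gamma}$. Then we take $\lambda_0$ from
Proposition~\ref{p:tails}. The series \eqref{e:series} is now dominated by a
convergent one, so it tends to zero. We conclude by \eqref{e:gron}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By \eqref{e:bounds} and Proposition~\ref{p:tails}, the supremum of $|\omega|$ on
a compact subset of $(0,\infty)\times\R^2$ is bounded in probability, uniformly
over smoothing $T$. We apply \eqref{e:ell2} to $w$, with a small $\delta$. This
upgrades the convergence in Proposition~\ref{p:stab} to locally uniform
convergence in probability.

So, if $T_n$ are smoothing and $T_n\to T$, the sequence $u^{T_n}$ is Cauchy in
probability, and its limit $u^T$ depends only on $T$. Both topologies are
metrizable, so a diagonal argument shows that the extension is continuous. This
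is (1).

For smoothing $T$ and $t\in I_j$ we have
$t^{1-1/\gamma}|u^T(t,x)|\leq C_L(1+d_j(x)^s)$. Thus (2) follows from
Proposition~\ref{p:tails}, after decreasing $\lambda_0$. It extends to all $T$
by Fatou's lemma.

By (1) and (2), $u^{T_n}(t,x)\to u^T(t,x)$ in $L^2(\Prob)$, and
$\E|u^{T_n}(t,x)|^2\leq C_Lt^{2/\gamma-2}$. Since
$\int_0^t(t-\tau)^{-1/\gamma}\tau^{2/\gamma-2}d\tau<\infty$, Lemma~\ref{l:tech}
and dominated convergence allow us to pass to the limit in \eqref{e:mild}. The
same holds for the mild equation started at a positive time. Finally, for
$f\in C_c^\infty$ we have $\nabla\Pi f\in L^1$, and
\[
\E|\jb{u^T(t)-z(t),f}|\leq C_L\|\nabla\Pi f\|_{L^1}\,t^{2/\gamma-1}\to0.
\]
As $\jb{z(t),f}\to\jb{u_0,f}$ in $L^2(\Prob)$, this proves (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
The operator $O_\rho f=\rho f(\rho\,\cdot)$ is unitary on $L^2$. For smoothing
$T$ we have $(u^T)_\rho=u^{O_\rho T}$, and $u^{TO}$ has the law of $u^T$ for
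every unitary $O$. Both facts extend to all $T$ by continuity. Hence
$(u^T)_\rho$ has the law of $u^{O_\rho TO_\rho^{-1}}$. The same argument applies
to translations and rotations.

For $T=I$ this gives the invariance, and with it the formula for the energy.
The constant $c$ is finite by (2) and positive by (3). If $T$ has symbol $\chi$,
then $O_\rho TO_\rho^{-1}$ has symbol $\chi(\cdot/\rho)$ and converges to $I$.
The asymptotic statements follow from (1), (2) and translation invariance.

Suppose that $u=u^I$ is Gaussian. It is centred by symmetry, so $-u$ has the
same law as $u$. For $0<t'<t$,
\[
u(t)-\e^{-(t-t')\Lambda^\gamma}u(t')
=-\int_{t'}^t\e^{-(t-\tau)\Lambda^\gamma}\Pi\Div(u\otimes u)\,d\tau.
\]
One side is odd in $u$ and the other is even, so both vanish. Letting $t'\to0$
in the integral we find $u=z$. Now test the integral against $\nabla^\perp f$,
divide by $t-t'$ and let $t'\to t$. We get $z\cdot\nabla\curl z=0$. This is
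impossible. Indeed $(z,\nabla\curl z)(t,0)$ is a non--degenerate Gaussian vector
in $\R^4$, because the polynomials $k_1$, $k_2$, $k_1|k|^2$, $k_2|k|^2$ are
linearly independent.
\end{proof}

\section{Additional remarks}

\begin{remark}[Weaker dissipation]
The condition $\gamma>\frac32$ is used only in Section~\ref{s:stab}, where we
need $s>1$. For every $\gamma\in(1,2)$ and $s\in(\gamma-1,2\gamma-2)$,
Propositions~\ref{p:step} and~\ref{p:tails} show that, for small $\lambda$,
\[
\E\exp\Bigl(\bigl(t^{1-1/\gamma}|u^T(t,x)|+t|\omega^T(t,x)|\bigr)^s\Bigr)
\]
is bounded uniformly in $t$, $x$ and in the smoothing contraction $T$.
\end{remark}

\begin{remark}[The Laplacian]
At $\gamma=2$ the proof breaks down for two reasons. The energy becomes
critical, so that \eqref{e:exp} cannot be met and bad regions need not shrink.
In addition $\int_0^t\E|z|^2d\tau$ diverges logarithmically, so that the
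quadratic term can no longer be estimated by its absolute value.
\end{remark}

It remains to prove the two kernel estimates used above.

\begin{lemma}\label{l:tech}
The kernel of $\e^{-t\Lambda^\gamma}\Pi\Div$ is bounded by
$C\rho^{-1}\varphi_\rho$, where $\rho=t^{1/\gamma}$. Moreover, if
$G\in L^1\cap L^2$ and $\pi=(-\Delta)^{-1}\Div\Div G$, there is a constant
$\bar\pi$ such that
\[
\|\jb x^{-1}(\pi-\bar\pi)\|_{L^2(\varphi)}
\leq C\|\jb x^{-1}G\|_{L^2(\varphi)}+C\int\varphi|G|.
\]
\end{lemma}
\begin{proof}
For the first statement take $t=1$, by scaling. The symbol is
$\e^{-|k|^\gamma}$ times a function that is homogeneous of degree one and smooth
away from the origin. Its dyadic piece at $|k|\sim2^i$ has a kernel bounded by
$C8^i\e^{-c2^{i\gamma}}(1+2^i|x|)^{-4}$. The sum over $i\in\Z$ is at most
$C\jb x^{-3}$.

The map $G\mapsto\pi$ is bounded on $L^2$. Away from the diagonal it has a
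convolution kernel $\mathsf k$ with $|\mathsf k(x)|\leq C|x|^{-2}$ and
$|\nabla\mathsf k(x)|\leq C|x|^{-3}$. Let $A_{-1}=\emptyset$, $A_0=B_2$ and
$A_i=B_{2^{i+1}}\setminus B_{2^i}$ for $i\geq1$. Let $\pi_i$ be the image of the
restriction of $G$ to $A_{i-1}\cup A_i\cup A_{i+1}$, and set
$\bar\pi=\int_{|y|\geq4}\mathsf k(-y)G(y)\,dy$. For $x\in A_i$,
\begin{multline*}
\pi(x)-\bar\pi-\pi_i(x)
=\int_{A_0\cup\dots\cup A_{i-2}}\mathsf k(x-y)G(y)\,dy
-\int_{4\leq|y|<2^{i+2}}\mathsf k(-y)G(y)\,dy\\
+\int_{|y|\geq2^{i+2}}\bigl(\mathsf k(x-y)-\mathsf k(-y)\bigr)G(y)\,dy,
\end{multline*}
where the first integral is absent if $i\leq1$. Each term is at most
$C\jb x\int\varphi|G|$. Since $\varphi$ is integrable, these terms account for
the second summand in the statement. Finally
\[
\sum_i2^{-5i}\|\pi_i\|_{L^2}^2\leq C\sum_i2^{-5i}\|G\|_{L^2(A_i)}^2
\leq C\|\jb x^{-1}G\|_{L^2(\varphi)}^2.\qedhere
\]
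\end{proof}

\end{document}
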